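# Unit-cost directed Steiner forests and pairwise spanners: an Õ(√n)-approximation and a matching integrality gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give $\tilde O(\sqrt n)$-approximation algorithms for unit-cost Directed Steiner Forest, for distance preservers, and for pairwise spanners with polynomially bounded integer lengths. The best previous ratios were $n^{4/7+\varepsilon}$ for the first problem and, for unit lengths, $n^{3/5+\varepsilon}$ for the other two. The first two algorithms also work online. We prove a matching $n^{1/2-o(1)}$ lower bound on the integrality gap of the flow LP with unit costs. Finally, we give an $O(n^{2/3+\varepsilon})$-competitive online algorithm for Directed Steiner Forest with arbitrary costs, the first with an exponent of $n$ below 1.

## 1. Problems and results

Let $G=(V,E)$ be a simple digraph on $n$ vertices with edge lengths $\ell\ge0$. A *demand* is a triple $(s,t,D)$ with $s\ne t$ and $d_G(s,t)\le D<\infty$. An $s$–$t$ walk is *feasible* if its length is at most $D$. An edge set *settles* the demand if it contains a feasible walk. We want a smallest edge set that settles all $k$ demands, and we call its size OPT. We treat two settings.

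* **(P) Distance preservers.** Lengths are arbitrary nonnegative rationals, and $D=d_G(s,t)$. When all lengths are zero, this is **unit-cost Directed Steiner Forest (DSF)**, also called Unweighted Directed Steiner Network.
* **(S) Pairwise spanners.** Lengths are integers in $[0,\mathrm{poly}(n)]$, and the bounds $D$ are arbitrary. We may assume that the bounds are integers of size at most $K=\mathrm{poly}(n)$.

In the online problems, $G$ is known, demands arrive one at a time from an oblivious adversary, and purchases are irrevocable.

A vector $x\in\mathbb R_{\ge0}^E$ *serves* a demand if there is a distribution $\mu$ on its feasible paths with $\Pr_{P\sim\mu}[e\in P]\le x_e$ for all $e$. The standard *flow LP* minimizes $\sum_e x_e$ over vectors serving every demand. Its value is $\mathrm{LP}\le\mathrm{OPT}$.

### Previous results

For unit-cost DSF, Chlamtáč, Dinitz, Kortsarz and Laekhanukit [CDKL] obtained ratio $O(n^{3/5+\varepsilon})$. Abboud and Bodwin [AB] improved this to $O(n^{4/7+\varepsilon})$. Following Feldman, Kortsarz and Nutov [FKN], they put forward $O(\sqrt n)$ as the natural target. Online, Bodwin and Le [BL] obtained $O(n^{3/5+\varepsilon})$ and asked whether the offline ratio can be matched.

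For preservers and pairwise spanners with unit lengths, the best ratios were $O(n^{3/5+\varepsilon})$ offline [CDKL] and $\tilde O(n^{2/3+\varepsilon})$ online [GLQ]. For general lengths the best ratio was $\tilde O(n^{4/5})$ [GLQ].

For DSF with arbitrary edge costs, the best offline ratios are $O(n^{2/3+\varepsilon})$ [BBMRY] and $O(k^{1/2+\varepsilon})$ [CEGS]. Only the second had been matched online, up to logarithms [CEKP]. Hoppenworth, Long, Mahabadi and Tarnawski [HLMT] recently proved an $\exp(\Omega(\sqrt{\log n}))$ online lower bound. They note that no $O(n^{a})$-competitive algorithm with $a<1$ was known for arbitrary costs.

Bodwin, Hoppenworth and Trabelsi [BHT] proved an $n^{1/2-o(1)}$ integrality gap for DSF with general costs, by way of vertex costs. For unit edge costs, the best gap we know of is the $n^{1/3-\varepsilon}$ bound of Dinitz and Krauthgamer [DK] for directed spanners.

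### New results

All our algorithms are randomized, run in polynomial time, and always meet the stated connection requirements. Their costs are bounded in expectation.

**Theorem 1.** One can find a solution of size $O(\sqrt n\log^{3/2}n)\cdot\mathrm{LP}$ in setting (P), and in particular for unit-cost DSF. One can find a solution of size $O(\sqrt n\log^{5/2}n)\cdot\mathrm{LP}$ in setting (S).

**Theorem 2.** Setting (P) has an online algorithm of cost $O(\sqrt n\log^2n)\cdot\mathrm{LP}$. For $0<\varepsilon\le1$, setting (S) has an online algorithm of cost $O(\sqrt{n/\varepsilon}\,\log^{7/2}n)\cdot\mathrm{LP}$ that connects each demand within length $(1+\varepsilon)D$.

**Theorem 3.** For every large $n$ there is an $n$-vertex unit-cost DSF instance with
$$\mathrm{OPT}/\mathrm{LP}\ \ge\ \sqrt n\cdot 2^{-O(\sqrt{\log n\log\log n})}.$$
The same holds for distance preservers and pairwise spanners with unit lengths.

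Thus the integrality gap of the flow LP is $n^{1/2\pm o(1)}$ for all three problems.

**Theorem 4.** For every fixed $\varepsilon>0$, online DSF with arbitrary nonnegative edge costs has an $O(n^{2/3+\varepsilon})$-competitive algorithm.

We do not improve the offline ratio for arbitrary costs. Theorem 3 concerns the LP and is not a hardness result.

### The idea

Grigorescu, Kumar and Lin [GKL] study graphs in which every edge has both a cost and a length. They call a demand *thick* if many vertices lie on paths that are simultaneously cheap and feasible. They settle thick demands by joining terminals to random vertices, using shortest paths subject to a cost budget.

We apply this idea to unit-cost problems by creating the costs ourselves. We first round the LP. An edge then costs 0 if the rounding bought it, and 1 otherwise. Our main structural result says that every demand left unsettled is thick at some cost scale. Moreover, the number of useful vertices grows in proportion to the scale. So vertices that need a large budget can be sampled proportionally less often.

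## 2. Preliminaries

Let $T$ be the set of endpoints of demands. In a feasible LP solution, each vertex of $T$ has incident $x$-mass at least 1. Hence
$$|T|\le 2\,\mathrm{LP}. \tag{1}$$

**Setting (P) is the case $K=0$.** For a demand $(s,t,d_G(s,t))$, give an edge $(u,v)$ auxiliary length 0 if $d_G(s,u)+\ell(u,v)=d_G(s,v)<\infty$, and auxiliary length 1 otherwise. An $s$–$t$ walk is feasible exactly when its auxiliary length is 0. In any statement about the feasible walks of a single demand, we may therefore assume integer lengths and $D\le K$, with $K=0$ in setting (P). In both settings there are at most $n^2(K+1)$ distinct demands. We ignore repeated demands.

**Solving the LP.** This step is standard [DK, GLQ]. By duality, $x$ serves a demand if and only if $z\cdot x\ge1$ for all $z$ in
$$Z=\{z\in[0,1]^E:\ z(P)\ge1\text{ for every feasible path }P\}.$$
One can separate over $Z$ by a shortest-path computation on $V\times\{0,\dots,D\}$. The ellipsoid method therefore minimizes $z\cdot x$ over $Z$. This gives a separation oracle for the flow LP, so the LP is solvable in polynomial time.

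Online we use the following result.

**Fact 5** ([BN]; polynomial-time version in [GLQ]). Consider $N$ nonnegative variables with positive costs. Batches of constraints $z\cdot y\ge1$, with $z\ge0$, arrive online, each batch with a polynomial-time separation oracle. A deterministic polynomial-time algorithm maintains a coordinatewise nondecreasing feasible $y$ whose cost is $O(\log N)$ times the current optimum.

## 3. Unsettled demands are thick

Fix one demand $(s,t,D)$ with integer lengths and $D\le K$, a vector $x$ serving it, and a parameter $w>0$. Let $H$ contain each edge $e$ independently with probability $\min(1,wx_e)$.

For a walk $Q$, let $c_H(Q)$ be the number of its steps that use edges outside $H$. Define
$$\rho(v)=\min\{c_H(Q):\ Q\text{ is a feasible walk through }v\},$$
with $\rho(v)=\infty$ if there is no such walk. A finite value is at most $2n$, since both halves of the walk can be shortened to paths. Put
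$$J=\lfloor\log_2(K+1)\rfloor+2,\qquad \delta=\frac1{n^3(K+1)},$$
$$\mathcal R=\Big\{\frac{i}{2g}:\ i\in\mathbb Z,\ g\in\{1,\dots,n\}\Big\}\cap[-2K-2,\,2K+2],\qquad \Lambda=\ln\frac{2n|\mathcal R|}{\delta}.$$
Since $|\mathcal R|\le 9n^2(K+1)$, we have $\Lambda=O(\log n)$.

**Theorem 6.** With probability at least $1-\delta$, either $H$ settles the demand or
$$\sum_{v\in V}\frac1{\rho(v)}\ \ge\ \frac{w}{32J^2\Lambda}.$$

### 3.1 Potentials

For $U\subseteq V$ and $\varphi:U\to\mathcal R$, say that an edge $(u,v)$ of $G[U]$ *violates* $\varphi$ if $\varphi(v)>\varphi(u)+\ell(u,v)$. Let $B(\varphi)$ be the set of violating edges. The next lemma is a variant of the antispanner counting argument of Berman et al. [BBMRY].

**Lemma 7.** With probability at least $1-\delta$, every nonempty $U\subseteq V$ and every $\varphi:U\to\mathcal R$ with $B(\varphi)\cap H=\emptyset$ satisfy $x(B(\varphi))\le|U|\Lambda/w$.

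*Proof.* A fixed edge set $B$ misses $H$ with probability at most $e^{-wx(B)}$. There are at most $(n|\mathcal R|)^i$ pairs $(U,\varphi)$ with $|U|=i$. The failure probability is therefore at most
$$\sum_{i\ge1}(n|\mathcal R|)^ie^{-i\Lambda}=\sum_{i\ge1}(\delta/2)^i\le\delta.\qquad\blacksquare$$

For the rest of this section, assume that $H$ satisfies the conclusion of Lemma 7. That conclusion covers all $U$ and $\varphi$, so we may choose them depending on $H$.

### 3.2 Replacing a path without making it longer

**Lemma 8.** Let $s\in U\subseteq V$ and $g\in\{1,\dots,n\}$. There is an edge set $B$ with $x(B)\le J|U|\Lambda/w$ and the following property. If $P$ is a path in $G[U]$ from $s$ to any vertex $v$, with $\ell(P)\le K$ and $|P\cap B|\le g$, then some $s$–$v$ walk $Q$ in $G$ has
$$\ell(Q)\le\ell(P)\qquad\text{and}\qquad c_H(Q)<2gJ.$$
The symmetric statement holds for paths ending at a fixed vertex $t\in U$.

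*Proof.* Let $F_u(i)$ be the minimum length of an $s$–$u$ walk with $c_H\le i$, or $\infty$ if there is none. We charge for $i$ through a convex penalty $\psi$.

Split the nonnegative integers into blocks $I_j=\{2gj,\dots,2g(j+1)-1\}$ for $j\ge0$. Define
$$\psi(0)=0,\qquad \psi(i+1)-\psi(i)=\frac{2^j}{2g}\quad(i\in I_j).$$
Then $\psi(i)\ge2^j-1$ for $i\in I_j$. For $0\le j<J$ and $u\in U$, put
$$\varphi_j(u)=\min\Big\{2K+2,\ \min_{i\in I_j}\big(F_u(i)+\psi(i)\big)\Big\}\in\mathcal R.$$
Every edge $(u,u')\in H$ satisfies $F_{u'}(i)\le F_u(i)+\ell(u,u')$ for all $i$. So no edge of $H$ violates any $\varphi_j$. By Lemma 7, the set $B=\bigcup_{j<J}B(\varphi_j)$ has $x(B)\le J|U|\Lambda/w$.

Let $P$ be as in the statement. Consider a prefix $P'$ of $P$ that ends at $u$ and has $a$ edges in $B$. We claim that there are $j\ge0$ and $i\in I_j$ with
$$F_u(i)+\psi(i)\ \le\ \ell(P')+a\,\frac{2^j}{2g}. \tag{2}$$
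Since $a\le g$ and $\psi(i)\ge2^j-1$, inequality (2) implies
$$F_u(i)\ \le\ \ell(P')+1-2^{j-1}. \tag{3}$$
As $F_u(i)\ge0$, it follows that $2^{j-1}\le K+1$, and hence $j<J$.

We prove (2) by induction on the prefix. For the empty prefix, take $i=j=0$. Suppose (2) holds for $P'$, and let $(u,u')$ be the next edge of $P$.

* Suppose $(u,u')\in B$. We have $F_{u'}(i+1)\le F_u(i)+\ell(u,u')$ and $\psi(i+1)=\psi(i)+2^j/(2g)$. The block of $i+1$ has index at least $j$. So (2) holds for the longer prefix, with $i+1$ and $a+1$.
* Suppose $(u,u')\notin B$. Then this edge does not violate $\varphi_j$, so
$$\varphi_j(u')\ \le\ \ell(P')+\ell(u,u')+a\,\frac{2^j}{2g}\ \le\ K+2^{j-1}\ <\ 2K+2.$$
Hence $\varphi_j(u')=F_{u'}(i')+\psi(i')$ for some $i'\in I_j$, and (2) holds for the longer prefix with $i'$.

For the whole path, (3) gives $F_v(i)<\ell(P)+1$. Lengths are integers, so $F_v(i)\le\ell(P)$. Also $i<2gJ$, because $j<J$. This gives $Q$.

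For the symmetric statement, reverse all edges. A reversed edge violates $\varphi$ exactly when the original edge violates $-\varphi$, and $\mathcal R=-\mathcal R$. So the conclusion of Lemma 7 also holds in the reversed graph. $\blacksquare$

### 3.3 Proof of Theorem 6

Suppose $H$ does not settle the demand. Then $\rho(v)\ge1$ for all $v$. For $r\in\{1,2,4,\dots\}$, put
$$U_r=\{v:\rho(v)\le r\},\qquad \mathcal P_r=\Big\{\text{feasible paths }P:\ r/2<\max_{v\in P}\rho(v)\le r\Big\}.$$
The sets $\mathcal P_r$ partition the feasible paths, and every path in $\mathcal P_r$ lies in $G[U_r]$. Let $\mu$ witness that $x$ serves the demand. For every edge set $B$ we have $\mathbb E_\mu|P\cap B|\le x(B)$. We show that
$$\mu(\mathcal P_r)\ \le\ \frac{16J^2\Lambda}{w}\cdot\frac{|U_r|}{r}. \tag{4}$$
We may assume $\mathcal P_r\ne\emptyset$. Then $s,t\in U_r$ and $r<2n$.

*Case $r<8J$.* On $U_r$, define $\varphi(u)=\min\{K+1,d_H(s,u)\}$. No edge of $H$ violates $\varphi$. Since $\varphi(s)=0$ and $\varphi(t)>D$, every feasible path in $G[U_r]$ contains a violating edge. Lemma 7 gives $\mu(\mathcal P_r)\le|U_r|\Lambda/w$, which implies (4).

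*Case $r\ge8J$.* Put $g=\lfloor r/(8J)\rfloor$. Apply Lemma 8 to $U_r$ twice, once from $s$ and once towards $t$. Let $B$ be the union of the two resulting sets, so that $x(B)\le2J|U_r|\Lambda/w$.

Suppose some $P\in\mathcal P_r$ has at most $g$ edges in $B$. For any $v\in P$, use Lemma 8 to replace the parts of $P$ before and after $v$. The result is a feasible walk through $v$ with $c_H<4gJ\le r/2$. Thus $\rho(v)<r/2$ for every $v\in P$, contradicting $P\in\mathcal P_r$.

So every path in $\mathcal P_r$ has at least $g+1>r/(8J)$ edges in $B$. Hence $\mu(\mathcal P_r)\le 8J\,x(B)/r$, which gives (4).

Summing (4) over the powers of two gives
$$1\ \le\ \frac{16J^2\Lambda}{w}\sum_{v}\ \sum_{r\ge\rho(v)}\frac1r\ \le\ \frac{32J^2\Lambda}{w}\sum_v\frac1{\rho(v)}.\qquad\blacksquare$$

## 4. The unit-cost algorithms

Put $\theta=32J^2\Lambda\ln(1/\delta)/w$. Give each vertex $v$ an independent random *budget* $\beta(v)\in\{0,\dots,2n\}$, independent of $H$, with
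$$\Pr[\beta(v)\ge r]=\min(1,\theta/r)\qquad(r=1,\dots,2n).$$
Then $\mathbb E\beta(v)\le\theta(1+\ln 2n)$.

Call $v$ a *hub* for a demand if $\beta(v)\ge\rho(v)$. Given an $H$ that does not settle the demand, the probability that there is no hub is at most $\exp(-\theta\sum_v1/\rho(v))$. Theorem 6 therefore gives
$$\Pr[\text{$H$ does not settle the demand and it has no hub}]\le2\delta. \tag{5}$$

For a terminal $u$ and a vertex $v$, let $Q^+(u,v)$ be a shortest $u$–$v$ path among those with $c_H\le\beta(v)$. Let $Q^-(u,v)$ be a shortest $v$–$u$ path under the same budget. Here we use the original lengths. When these paths exist, they can be found by a shortest-path computation on $V\times\{0,\dots,\beta(v)\}$.

If $v$ is a hub for $(s,t,D)$, split the walk defining $\rho(v)$ at $v$. Both halves respect the budget, so
$$\ell(Q^+(s,v))+\ell(Q^-(t,v))\le D. \tag{6}$$

### Proof of Theorem 1

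The algorithm is as follows.

1. Solve the flow LP, sample $H$, and buy $H$.
2. Draw the budgets. For all $u\in T$ and $v\in V$, buy $Q^+(u,v)$ and $Q^-(u,v)$ when they exist.
3. Buy a shortest path for each demand that is still unsettled.

Step 1 costs at most $w\cdot\mathrm{LP}$ in expectation. Each path in Step 2 adds at most $\beta(v)$ edges. By (1), the expected cost of Step 2 is at most
$$2|T|\,n\,\theta(1+\ln2n)=O\Big(\frac{J^2n\log^3n}{w}\Big)\cdot\mathrm{LP}. \tag{7}$$
By (5) and (6), the expected cost of Step 3 is at most $n^2(K+1)\cdot2\delta\cdot n=2$.

Taking $w=J\sqrt n\log^{3/2}n$ gives total expected cost $O(J\sqrt n\log^{3/2}n)\cdot\mathrm{LP}$. We have $J=2$ in setting (P) and $J=O(\log n)$ in setting (S). $\blacksquare$

### Proof of Theorem 2

At the start, draw the budgets and independent uniform thresholds $\xi_e\in(0,1]$. Maintain $x$ by Fact 5, and always own $H=\{e:\xi_e\le wx_e\}$.

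The vector $x$ depends only on the demand sequence. So at each arrival, after $x$ is updated, $H$ has the distribution of Section 3, and (5) holds. The expected final size of $H$ is $O(w\log n)\cdot\mathrm{LP}$.

When $(s,t,D)$ arrives, update $x$ and $H$. Then compute $Q^+(s,v)$ and $Q^-(t,v)$ for every $v$, using the current $H$. Each such path belongs to a *slot*, namely its triple (terminal, $v$, sign). We limit the number of purchases per slot.

*Setting (P).* Buy the path if it is a shortest path of $G$ and nothing has been bought for its slot. If $v$ is a hub, (6) forces both paths to be shortest paths of $G$. So both slots now hold shortest paths, and the demand is settled. Each slot is used at most once, so (7) bounds the cost. Take $w=\sqrt n\log n$.

*Setting (S).* Consider only paths of length at most $K$. Buy the path if its slot is unused, or if the last path bought for the slot is more than $1+\varepsilon$ times as long. By (6), a demand with a hub is then connected within length $(1+\varepsilon)D$. Lengths are integers, so each slot is used $O(\varepsilon^{-1}\log n)$ times, and (7) grows by this factor. Take $w=\sqrt{n/\varepsilon}\,\log^{5/2}n$.

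In both settings, if the demand is still not connected as required, buy a shortest path. These purchases have total expected cost at most 2, as before. The stated bounds follow. $\blacksquare$

## 5. The integrality gap: proof of Theorem 3

We take a random lift of a layered graph with many unique paths. The base graph combines Behrend's convexity argument [Beh] with Hesse's alternation of coordinates [Hes]. Random matchings appear in the gap instances of [CHK, DK], and unique-path systems appear in [BHT].

With unit costs the LP pays for every matching, so each matching must be shared by many demands. Different demands then have no independent randomness, and the analysis has to do without it.

### 5.1 Construction

Let $m$ be large. Put
$$b=2^{\lceil m\log_2m\rceil},\quad q=b^m,\quad \lambda=\log_2q,\quad R=1000\lambda^3,\quad h=Rm,\quad \Gamma=\mathbb Z_{Rb}^m\times\mathbb Z_{hb^2}.$$
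For large $m$ we have $R\le b$ and $hb^2\le q$. Hence $|\Gamma|=R^mhb^2q\le q^3$.

For $1\le i\le h$, let $\bar\imath\in\{1,\dots,m\}$ be congruent to $i$ modulo $m$. The *base graph* has vertices $(i,z)$ for $0\le i\le h$ and $z\in\Gamma$. Its edges are
$$(i-1,z)\to\big(i,\ z+(a\,\mathbf e_{\bar\imath},\,a^2)\big),\qquad a\in\{0,\dots,b-1\},$$
where $\mathbf e_1,\dots,\mathbf e_m$ are the unit vectors.

A *line* is a path that starts in layer 0, fixes a direction $y\in\{0,\dots,b-1\}^m$, and uses $a=y_{\bar\imath}$ at step $i$, for $i=1,\dots,h$. There are $k=|\Gamma|q$ lines. Vertices in layers $0,m,2m,\dots,Rm$ are called *checkpoints*. We need three properties.

**(a) Every base vertex lies on exactly $q$ lines.** Each direction determines exactly one line through the vertex.

**(b) A line is the only path between its endpoints.** Suppose a path with steps $a_1,\dots,a_h$ has the same endpoints as a line with direction $y$. For both paths, each coordinate of the total displacement is nonnegative and smaller than its modulus. So, over the integers, $\sum_{i:\bar\imath=j}a_i=Ry_j$ for each $j$, and $\sum_ia_i^2=R\|y\|^2$. Expanding gives $\sum_i(a_i-y_{\bar\imath})^2=0$.

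**(c) Distinct lines share at most one checkpoint.** Suppose lines with directions $y,y'$ meet in layers $jm<j'm$. Then $(j'-j)y\equiv(j'-j)y'\pmod{Rb}$, and all coordinates on both sides lie in $[0,Rb)$. So $y=y'$, and the lines coincide.

Now replace each base vertex $u$ by a *fiber* $\{u\}\times[q]$. For each base edge $e=(u,v)$, choose an independent uniform permutation $\pi_e$ of $[q]$. Add the edges $(u,\alpha)\to(v,\pi_e(\alpha))$ for all $\alpha\in[q]$.

For each $z\in\Gamma$, add a source $s_z$ with edges to the whole fiber of $(0,z)$, and a sink $t_z$ with edges from the whole fiber of $(h,z)$. For each line from $(0,z)$ to $(h,z')$, create the demand $(s_z,t_{z'})$.

Each line lifts to $q$ vertex-disjoint paths, which we call its *strands*. By (b), the paths connecting a demand are exactly these strands, extended to the source and the sink. So $x\equiv1/q$ is feasible, and
$$\mathrm{LP}\le|\Gamma|(hb+2)\le2hb|\Gamma|. \tag{8}$$

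### 5.2 Light sets of strands rarely merge

Call a set $\mathcal S$ of strands *light* if its union contains at most $q/h$ vertices of each fiber. Define its *excess* by
$$\mathrm{ex}(\mathcal S)=\sum_v(\mathrm{indeg}(v)-1).$$
The sum runs over the vertices of the union outside layer 0, and in-degrees are taken in the union.

**Lemma 9.** With positive probability, every light set $\mathcal S$ satisfies $\mathrm{ex}(\mathcal S)\le6\lambda|\mathcal S|$.

*Proof.* A strand is specified by a line and a starting label in $[q]$. So there are at most $(kq)^p\le q^{5p}$ sequences of $p$ specifications. Fix one.

Trace its strands in order, revealing each value $\pi_e(\alpha)$ when it is first needed. Stop if some fiber has more than $q/h$ visited vertices. Call a revealed value a *collision* if it leads to a vertex that was already visited. If the strands form a light set, the process runs to the end, and the number of collisions equals the excess.

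Suppose that $a$ values of $\pi_e$ are known and the head fiber has $a'\le q/h$ visited vertices. The $a$ known images are among the visited vertices. So the next revealed value of $\pi_e$ is a collision with conditional probability
$$\frac{a'-a}{q-a}\le\frac{a'}q\le\frac1h.$$
At most $ph$ values are revealed. The probability of at least $6\lambda p$ collisions is therefore at most
$$\binom{ph}{6\lambda p}h^{-6\lambda p}\le\Big(\frac{e}{6\lambda}\Big)^{6\lambda p}\le 2^{-6\lambda p}=q^{-6p}.$$
A union bound gives failure probability at most $\sum_{p\ge1}q^{-p}<1$. $\blacksquare$

Fix permutations for which the conclusion of Lemma 9 holds.

### 5.3 A small solution forces many merges

**Lemma 10.** $\mathrm{OPT}>k/(4h)$.

*Proof.* Suppose a solution has at most $k/(4h)$ edges. For each demand, choose a connecting path in the solution and take its strand. Let $A$ be the vertex set of these $k$ strands. Each vertex of $A$ has an outgoing edge in the solution, so $|A|\le k/(4h)$.

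At most $k/(4q)$ fibers contain more than $q/h$ vertices of $A$. Discard the chosen strands that meet these fibers. By (a), at most $k/4$ are discarded. The remaining set $\mathcal Q$ is light, and so is each of its subsets.

At most $|A|\le k/4$ strands of $\mathcal Q$ contain a vertex lying on no other strand of $\mathcal Q$. So at least $k/2$ strands of $\mathcal Q$ have the following property: each of their $R+1$ checkpoints lies on between 1 and $q-1$ other strands of $\mathcal Q$. Here a checkpoint of a strand is one of its vertices in the layers $0,m,\dots,Rm$.

Say that such a checkpoint has *class* $j\in\{1,\dots,\lambda\}$ if this number of other strands lies in $[2^{j-1},2^j)$. By two applications of the pigeonhole principle, there is a $j$ such that at least $k/(2\lambda)$ strands each have at least $R/\lambda$ checkpoints of class $j$. Call these strands *good*.

Form $\mathcal S$ by keeping each strand of $\mathcal Q$ independently with probability $\nu=2^{-j}$. Call a vertex *private* if it lies on exactly one strand of $\mathcal S$, and *shared* if it lies on at least two. An *entry edge* is an edge of the union of $\mathcal S$ that goes from a private vertex to a shared vertex.

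An entry edge lies on only one strand of $\mathcal S$. Another strand must reach its head by a different edge, so the head has in-degree at least 2. Since $d\le2(d-1)$ for $d\ge2$,
$$\#\{\text{entry edges}\}\le2\,\mathrm{ex}(\mathcal S)\le12\lambda|\mathcal S|.$$
The expected number of entry edges is thus at most $12\lambda\nu k$.

Now condition on a good strand $P$ being kept. A class-$j$ checkpoint of $P$ is private with probability $(1-\nu)^d$ for some $d\in[1/(2\nu),1/\nu)$. Since $\nu\le1/2$, this probability lies in $[1/4,3/4]$. By (c), no other strand of $\mathcal Q$ contains two checkpoints of $P$. So these events are independent.

Take $R/\lambda$ class-$j$ checkpoints of $P$ and group them, in order along $P$, into $R/(2\lambda)$ consecutive pairs. For each pair, with probability at least $1/16$, the first vertex is private and the second is shared. In that case $P$ has an entry edge between them. Entry edges obtained from different pairs or different strands are distinct. So the expected number of entry edges is at least
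$$\frac{k}{2\lambda}\cdot\nu\cdot\frac{R}{2\lambda}\cdot\frac1{16}=\frac{1000}{64}\lambda\nu k>12\lambda\nu k,$$
a contradiction. $\blacksquare$

By (8) and Lemma 10, $\mathrm{OPT}/\mathrm{LP}\ge q/(8h^2b)$. The graph has $n=|\Gamma|((h+1)q+2)$ vertices. Therefore
$$\log_2n=2\lambda+O(m\log m),\qquad \log_2(\mathrm{OPT}/\mathrm{LP})\ge\lambda-O(m\log m).$$
Since $\lambda=m^2\log_2m+O(m)$, we have $m\log m=O(\sqrt{\log n\log\log n})$. This gives the claimed gap. Increasing $m$ by one changes $\log n$ by $O(m\log m)$, so adding isolated vertices covers every large $n$.

Finally, every source–sink path has exactly $h+2$ edges. With unit lengths and $D=h+2$, the same graph is a distance preserver instance and a pairwise spanner instance, with the same OPT and LP. This proves Theorem 3. $\blacksquare$

## 6. Arbitrary costs online: proof of Theorem 4

In this section edges have costs $c_e\ge0$, there are no length constraints, and $d$ denotes distance with respect to $c$.

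The offline algorithms of [FKN, BBMRY, GKL] treat thin demands in two ways, according to whether their paths in an optimal solution are cheap or expensive. They choose between the two by comparing densities over all remaining demands, which cannot be done online. We instead put both options into one covering program and let Fact 5 choose. The rounding of the second option follows [CEKP].

Put $\eta=\varepsilon/3$. We use three known results.

**(F1) Height reduction** [Zel, HRZ, CEGS]. For each $v\in V$, one can construct in polynomial time a rooted tree $Y_v^+$ with edge costs and with nodes labeled by vertices of $V$. For every $S\subseteq V$, the cheapest rooted subtree containing all labels in $S$ costs between 1 and $O(n^\eta)$ times the cheapest subgraph of $G$ connecting $v$ to all of $S$. Let $Y_v^-$ be the corresponding tree for the reversed graph.

**(F2) Group Steiner rounding** [GKR]. In a rooted tree with $N$ nodes, suppose that capacities $y$ support a unit flow from the root to each of at most $N$ node sets, separately. Then some rooted subtree meets all these sets and costs $O(\log^2N)$ times the cost of $y$.

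**(F3) Online Directed Steiner Tree** [CEKP]. There is a randomized polynomial-time $O(n^\eta)$-competitive algorithm for demands with a common source, and likewise for demands with a common sink.

Put $\alpha=n^{2/3}$. Demands at distance zero are settled for free, and repeated demands are ignored. The algorithm works in phases. Each phase has a guess $\tau$ for OPT and uses fresh randomness. The first guess is the distance of the first demand at positive distance.

For a demand $(s,t)$, let
$$U=\{v:\ d(s,v)+d(v,t)\le\tau/\alpha\}.$$
This set is either empty or contains $s$ and $t$. The demand is *thick* if $|U|\ge\alpha$, and *thin* otherwise.

**Thick demands.** At the start of the phase, sample each vertex with probability $\min(1,3\ln n/\alpha)$. Except with probability $n^{-3}$, a thick demand has a sampled vertex $v\in U$. Buy fixed cheapest paths from $s$ to $v$ and from $v$ to $t$. Each sampled vertex accounts for at most $2n$ such paths, each of cost at most $\tau/\alpha$. The expected cost in the phase is at most $6n^2\tau\ln n/\alpha^2=6\alpha\tau\ln n$.

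**The covering program.** There is a variable $y_e$ of cost $\alpha c_e$ for each $e\in E$. There is also a variable for each edge of each tree $Y_v^\pm$, with its tree cost. Variables of cost zero are fixed to 1.

For a thin demand $(s,t)$, form a network from the following disjoint parts.

* The graph $G[U]$. Flow may enter it at $s$ and leave it at $t$.
* For each $v$, the tree $Y_v^-$ directed towards its root and the tree $Y_v^+$ directed away from its root, with the two roots identified. Flow may enter at nodes of $Y_v^-$ labeled $s$ and leave at nodes of $Y_v^+$ labeled $t$.

We require that the capacities $y$ support a total flow of 1. This is a family of cut constraints, which can be separated by a minimum-cut computation. We maintain $y$ by Fact 5.

*Claim. If $\tau\ge\mathrm{OPT}$, the program has optimum $O(\alpha n^\eta\log n)\,\tau$.*

Fix an optimal solution $F^*$ and a path in it for each demand. A path of cost at most $\tau/\alpha$ lies in the graph $G[U]$ of its demand. Setting $y=1$ on $F^*$ serves all such demands, at cost at most $\alpha\tau$.

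The other paths each cost more than $\tau/\alpha$, while $c(F^*)\le\tau$. So in any collection of them, some edge lies on at least a $1/\alpha$ fraction. A greedy choice therefore gives $O(\alpha\log n)$ vertices that meet all these paths. For each chosen vertex $v$, the sources of the paths through $v$ reach $v$ in $F^*$, and $v$ reaches their sinks. By (F1), subtrees of $Y_v^-$ and $Y_v^+$ of total cost $O(n^\eta)\tau$ serve these demands. This proves the claim.

Hence, for a suitable $M=O(\alpha n^\eta\log^2n)$, the maintained solution costs at most $M\tau$ whenever $\tau\ge\mathrm{OPT}$. If an update would make it exceed $M\tau$, we double $\tau$ and start a new phase with the current demand. All purchased edges are kept. The phases and the vectors $y$ depend only on the demand sequence, and the guesses sum to at most $4\,\mathrm{OPT}$.

**Rounding.** At the start of the phase, draw independent uniform $\xi_e,\xi_v\in(0,1]$. For a thin demand, compute a unit flow in its network. Let $f_0$ be the amount through $G[U]$, and let $f_v$ be the amount through the trees of $v$.

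*Case $f_0\ge1/2$.* Throughout the phase, we buy every $e\in E$ with $\xi_e\le2(\alpha+3\ln n)y_e$. This has expected cost $O(M\tau)$. The graph $G[U]$ has at most $2^\alpha$ $s$–$t$ cuts, each of capacity at least $1/2$. So the demand is left unconnected with probability at most $2^\alpha e^{-\alpha-3\ln n}\le n^{-3}$.

*Case $f_0<1/2$.* Put $\zeta_v=\max\{1/(4n),\ \xi_v/(12\ln n)\}$. The values $f_v$ that are at least $1/(4n)$ sum to at least $1/4$. So, except with probability $e^{-3\ln n}=n^{-3}$, some $v$ has $f_v\ge\zeta_v$. Choose such a $v$. Pass $(s,v)$ to a copy of (F3) with sink $v$, and pass $(v,t)$ to a copy with source $v$.

To bound the cost of the second case, let $y$ be the last accepted vector of the phase, and let $C_v$ be its cost on the two trees of $v$. The capacities $y/\zeta_v$ support a unit flow for each request passed to $v$. By (F2) and (F1), the two instances at $v$ have total optimum $O(\log^2n)\,C_v/\zeta_v$. Their requests are independent of the random choices made inside (F3). We also have $\mathbb E[1/\zeta_v]=O(\log^2n)$ and $\sum_vC_v\le M\tau$. So the expected cost in the phase is $O(n^\eta\log^4n)\,M\tau$.

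If any demand is left unconnected, we buy a cheapest path for it, which costs at most OPT. There are at most $n^2$ demands, and each needs this with probability at most $n^{-3}$. Summing over the phases, the total expected cost is
$$O(n^{2/3+2\eta}\log^6n)\cdot\mathrm{OPT}=O(n^{2/3+\varepsilon})\cdot\mathrm{OPT}.\qquad\blacksquare$$

## References

* **[AB]** A. Abboud, G. Bodwin. Reachability preservers: new extremal bounds and approximation algorithms. SODA 2018; full version arXiv:1710.11250.
* **[BBMRY]** P. Berman, A. Bhattacharyya, K. Makarychev, S. Raskhodnikova, G. Yaroslavtsev. Approximation algorithms for spanner problems and Directed Steiner Forest. *Information and Computation*, 2013.
* **[Beh]** F. Behrend. On sets of integers which contain no three terms in arithmetical progression. *PNAS*, 1946.
* **[BHT]** G. Bodwin, G. Hoppenworth, O. Trabelsi. Bridge girth: a unifying notion in network design. FOCS 2023; arXiv:2212.11944.
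* **[BL]** G. Bodwin, T. Le. Improved online reachability preservers. SODA 2025; arXiv:2410.20471.
* **[BN]** N. Buchbinder, J. Naor. Online primal-dual algorithms for covering and packing. *Mathematics of Operations Research*, 2009.
* **[CDKL]** E. Chlamtáč, M. Dinitz, G. Kortsarz, B. Laekhanukit. Approximating spanners and Directed Steiner Forest: upper and lower bounds. *ACM Transactions on Algorithms*, 2020.
* **[CEGS]** C. Chekuri, G. Even, A. Gupta, D. Segev. Set connectivity problems in undirected graphs and the Directed Steiner Network problem. *ACM Transactions on Algorithms*, 2011.
* **[CEKP]** D. Chakrabarty, A. Ene, R. Krishnaswamy, D. Panigrahi. Online buy-at-bulk network design. *SIAM Journal on Computing*, 2018.
* **[CHK]** M. Charikar, M. Hajiaghayi, H. Karloff. Improved approximation algorithms for label cover problems. *Algorithmica*, 2011.
* **[DK]** M. Dinitz, R. Krauthgamer. Directed spanners via flow-based linear programs. STOC 2011.
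* **[FKN]** M. Feldman, G. Kortsarz, Z. Nutov. Improved approximation algorithms for Directed Steiner Forest. *Journal of Computer and System Sciences*, 2012.
* **[GKL]** E. Grigorescu, N. Kumar, Y.-S. Lin. Approximation algorithms for directed weighted spanners. arXiv:2307.02774, 2023.
* **[GKR]** N. Garg, G. Konjevod, R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. *Journal of Algorithms*, 2000.
* **[GLQ]** E. Grigorescu, Y.-S. Lin, K. Quanrud. Online directed spanners and Steiner forests. APPROX 2021; arXiv:2103.04543.
* **[Hes]** W. Hesse. Directed graphs requiring large numbers of shortcuts. SODA 2003.
* **[HLMT]** G. Hoppenworth, Y. Long, S. Mahabadi, J. Tarnawski. Hardness of online Directed Steiner Network. arXiv:2609.22605, 2026.
* **[HRZ]** C. Helvig, G. Robins, A. Zelikovsky. An improved approximation scheme for the group Steiner problem. *Networks*, 2001.
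* **[Zel]** A. Zelikovsky. A series of approximation algorithms for the acyclic directed Steiner tree problem. *Algorithmica*, 1997.
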